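\documentclass{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\var}{var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\kML}{\kappa_{\mathrm{ML}}}
\newcommand{\kBP}{\kappa_{\mathrm{BP}}}
\newcommand{\wick}[1]{{:}#1{:}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Phase transitions for separation and sparse recovery\\ with fixed $p/n\to\kappa\in(0,1)$ designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We locate two phase transitions of high-dimensional statistics for design matrices that are not random. The $n\times p$ design, with $p/n\to\kappa\in(0,1)$, must have a hat matrix whose diagonal entries are asymptotically equal and whose off-diagonal entries have fourth powers summing to $O(1/n)$ in each row. For logistic regression with a signal in a typical direction, we prove that the maximum likelihood estimate exists below the Cand\`es--Sur curve and that the data are completely separated above it. For basis pursuit with a random sign pattern, we prove that exact recovery sets in at the Donoho--Tanner curve. This establishes, for signed real signals, the universality that has been observed numerically for partial Hadamard matrices and deterministic tight frames. The proofs shrink and smooth the responses, as in the analysis of Diaconis--Ylvisaker prior penalized likelihood, and use approximate message passing to build approximate certificates. A covering bound for the large coordinates of vectors in the column space then gives exact conclusions. As a by-product, almost every Boolean function of $d$ bits is the sign of a polynomial with $(1/2+o(1))2^d$ monomials.
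\end{abstract}

\section{Introduction}

\subsection{Separation in logistic regression}

Let $X$ be an $n\times p$ matrix of rank $p$, with rows $x_i^\top$, column space $L$ and hat matrix $H=X(X^\top X)^{-1}X^\top$. In logistic regression, $y_1,\dots,y_n\in\{0,1\}$ are independent with
\begin{equation}\label{eq:model}
\Pr(y_i=1)=\zeta'(x_i^\top\beta_0),\qquad \zeta(x)=\log(1+e^x).
\end{equation}
Put $Y_i=2y_i-1$, and call $u\in\R^n$ \emph{concordant} if $u\ne0$ and $Y_iu_i\ge0$ for all $i$. The maximum likelihood (ML) estimate exists if and only if $L$ contains no concordant vector (Albert and Anderson, 1984). The data are completely separated if some $v\in L$ has $Y_iv_i>0$ for all $i$. By Gordan's theorem of the alternative, this happens if and only if $L^\perp$ contains no concordant vector.

Cand\`es and Sur (2020) consider normal covariates, intercept $\theta_0$, signal strength $\gamma^2$ and $p/n\to\kappa$. They show that the probability of existence drops from one to zero as $\kappa$ crosses
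\begin{equation}\label{eq:kml}
\kML=\min_{t_0,t_1\in\R}\E\{Y(t_0+t_1Z+G)\}_-^2 .
\end{equation}
Here $x_\pm=\max(\pm x,0)$. Throughout, $Z,G\sim\mathrm N(0,1)$ and $U\sim\mathrm U(0,1)$ are independent, $y=\ind\{U<\zeta'(\theta_0+\gamma Z)\}$ and $Y=2y-1$.

\subsection{Sparse recovery}

Basis pursuit estimates $\xi_0\in\R^n$ from the $p$ measurements $X^\top\xi_0$ by solving
\begin{equation}\label{eq:bp}
\min_{\xi\in\R^n}\|\xi\|_1\quad\text{subject to}\quad X^\top\xi=X^\top\xi_0 .
\end{equation}
Suppose that $X$ has independent standard normal entries and that a fraction $\rho\in(0,1)$ of the entries of $\xi_0$ is nonzero. The probability of exact recovery then rises from zero to one as $\kappa$ crosses the Donoho--Tanner curve
\begin{equation}\label{eq:kbp}
\kBP(\rho)=\min_{\vartheta\ge0}\left\{\rho(1+\vartheta^2)+(1-\rho)\E(|G|-\vartheta)_+^2\right\};
\end{equation}
see Donoho (2006), and Amelunxen et al.\ (2014) for this form of the curve.

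\subsection{Removing the randomness from the design}

Both curves are believed to apply far beyond normal designs. Donoho and Tanner (2009) observed \eqref{eq:kbp} for partial Hadamard and Fourier matrices and asked which matrices share it. Monajemi et al.\ (2013) observed it for fully deterministic matrices, such as unions of two incoherent bases and equiangular frames, when the signal is random. Cand\`es and Sur (2020) raise the corresponding question about the reach of \eqref{eq:kml}.

The available proofs use independence within the design. Curve \eqref{eq:kbp} is known for independent entries (Bayati et al., 2015; Oymak and Tropp, 2018) and for certain independent measurement vectors (Abbasi et al., 2019). Separation thresholds are known for several models with independent rows (Tang and Ye, 2020; Montanari et al., 2023). For a fixed design, Cover (1965) gives the separation threshold only when there is no signal and the rows are in general position, which fails for many two-level designs. The guarantees of exact recovery for general incoherent matrices allow $O(p/\log n)$ nonzero entries (Tropp, 2008; Cand\`es and Plan, 2009), and so do not reach any $\rho>0$.

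\subsection{Approximate message passing for structured designs}

Approximate message passing (AMP) describes convex estimators through recursions with asymptotically normal iterates (Bayati and Montanari, 2011; Sur and Cand\`es, 2019). Dudeja et al.\ (2023) and Wang et al.\ (2024) extend that description to matrices that are randomised only through signs or signed permutations. The closest work to ours is Dudeja et al.\ (2024), who prove universality of the limiting error of strongly convex penalized least squares for nearly deterministic matrices with randomly signed columns.

Such results control averages over coordinates. Separation and exact recovery can be decided by a vector supported on $o(n)$ coordinates, which averages do not detect. For Hadamard-type designs, $L$ and $L^\perp$ can contain such vectors.

\subsection{Our contribution}

Under two conditions on the entries of $H$, we: 1) prove that \eqref{eq:kml} is the threshold for the existence of the ML estimate; 2) prove that \eqref{eq:kbp} is the threshold for exact recovery; and 3) improve the bound on the number of monomials needed to represent a typical Boolean function. To our knowledge, 1) with a nonzero signal and 2) are the first such results for deterministic designs.

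We start from an idea of Sterzinger and Kosmidis (2023). They write the conjugate prior penalty of Diaconis and Ylvisaker (1979) as a shrinkage of the responses, and they smooth the responses so that AMP applies. This gives a fit that can be analysed on both sides of the phase transition. They use it for estimation with normal covariates, as does Sterzinger (2026) for models with an intercept. We use it to find the transition itself. The fitted values certify separation on one side, and the residuals certify existence on the other. For basis pursuit, we shrink and smooth the subgradient constraints in the same way.

Two further tools are needed: a state evolution that uses no randomness in the design, and a bound on large coordinates. All proofs are in the Supplementary Material that follows the main text.

\section{Diaconis--Ylvisaker pseudo-responses}\label{sec:dy}

With prior mode zero and shrinkage parameter $\alpha\in(0,1)$, the penalized estimator is the ML estimator for the pseudo-responses $\alpha y_i+(1-\alpha)/2$. It exists for all data. Its linear predictor lies in $L$ and its residual vector lies in $L^\perp$. We construct the population version of this pair.

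Every square-integrable $h=h(Z,G,U)$ has an orthogonal decomposition
\[
h=h_0+h_ZZ+h_GG+h_\perp,\qquad h_0=\E h,\quad h_Z=\E(hZ),\quad h_G=\E(hG).
\]
For $\nu\in(0,1)$, call $h$ \emph{$\nu$-admissible} if it is Lipschitz, $h_G>0$, and
\begin{equation}\label{eq:adm}
(1-\nu)\E h_\perp^2\le\nu h_G^2,\qquad (1-\nu)\var(\partial_Gh)<\nu h_G^2 .
\end{equation}
The first inequality will let us realise $h$ in a subspace of dimension about $\nu n$. The second will make the AMP recursion contract.

Let $\alpha\in(1/2,1)$ and $\lambda=1-\alpha$. Let $\tilde y$ be the projection of $1/2+\{\zeta'(\theta_0+\gamma Z)-U\}/\lambda^2$ onto $[0,1]$. The pseudo-response $y^*=\alpha\tilde y+\lambda/2$ is a Lipschitz function of $(Z,U)$, takes values in $[\lambda/2,1-\lambda/2]$, and satisfies $\E(y^*-y)^2\le4\lambda^2$. Consider
\begin{equation}\label{eq:pop}
\min_{h\in\mathcal K}\E\{\zeta(h)-y^*h\},\qquad
\mathcal K=\left\{h:\{(1-\kappa)\E h_\perp^2\}^{1/2}\le\kappa^{1/2}h_G\right\}.
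\end{equation}
The use of a convex problem in $L^2$ to solve state evolution equations follows Bellec and Koriyama (2025).

\begin{proposition}\label{prop:dy}
For every $\kappa\in(0,1)$, problem \eqref{eq:pop} has a minimiser $h$. Let $r=y^*-\zeta'(h)$ and $q\ge2$.
\begin{enumerate}
\item[(a)] $h$ is $\kappa$-admissible, $-r$ is $(1-\kappa)$-admissible, and $r_0=r_Z=0$.
\item[(b)] If $\kappa>\kML$, then $\E(1-Yh)_+^q\to0$ as $\alpha\to1$.
\item[(c)] If $\kappa<\kML$, then the infimum of $\E(1-BYr)_+^q$ over $\alpha$ and $B>0$ is zero.
\end{enumerate}
\end{proposition}

\section{Phase transitions for fixed designs}

\subsection{Preamble}

We consider a deterministic sequence of designs, with the following properties as $n\to\infty$.
\begin{enumerate}
\item[(i)] \textit{Proportional asymptotics}: $p/n\to\kappa\in(0,1)$.
\item[(ii)] \textit{Equal leverages}: $\max_i|H_{ii}-\kappa|\to0$.
\item[(iii)] \textit{Incoherence}: $\max_i\sum_{j\ne i}H_{ij}^4\le C_0/n$ for a constant $C_0$.
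\end{enumerate}
These conditions depend only on $L$, so they are unaffected by linear reparameterisation. They hold, for example, if the rows of $X$ form a unit-norm tight frame with inner products $O(p^{-1/2})$ and (i) holds, because then $H=(p/n)XX^\top$. This includes real equiangular tight frames and unions of mutually unbiased real bases. By conditioning, our results also cover random designs that satisfy (i)--(iii) with high probability, which always means with probability tending to one.

\subsection{Existence of the ML estimate}

\begin{theorem}\label{thm:ml}
Assume (i)--(iii), and let the first column of $X$ be the vector of ones. Fix $\theta_0\in\R$ and $\gamma\ge0$. Draw $\beta_0\sim\mathrm N\{\theta_0e_1,\gamma^2\kappa^{-1}(X^\top X)^{-1}\}$, where $e_1$ is the first unit vector, and then draw the responses from \eqref{eq:model}. With high probability,
\begin{enumerate}
\item[(a)] if $\kappa<\kML$, the ML estimate exists;
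\item[(b)] if $\kappa>\kML$, the data are completely separated.
\end{enumerate}
\end{theorem}

The linear predictors are $\theta_0+\gamma z_i$ with $z\sim\mathrm N(0,H/\kappa)$. The signal therefore has asymptotic strength $\gamma^2$ and a uniformly distributed direction in $L$. By Markov's inequality, the conclusions hold for each fixed $\beta_0$ outside a set of vanishing probability.

Condition (iii) cannot simply be dropped. A one-way layout with groups of fixed size $k$ satisfies (i) and (ii) with $\kappa=1/k$. With high probability some group has identical responses, so the ML estimate fails to exist however small $\kappa$ is.

\subsection{Exact recovery by basis pursuit}

\begin{theorem}\label{thm:bp}
Assume (i)--(iii), and fix $\rho\in(0,1)$. Let $s_1,\dots,s_n$ be independent, equal to $1$ and $-1$ with probability $\rho/2$ each, and zero otherwise. With high probability, the following holds for every $\xi_0$ with sign vector $s$.
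\begin{enumerate}
\item[(a)] If $\kappa>\kBP(\rho)$, then $\xi_0$ is the unique solution of \eqref{eq:bp}.
\item[(b)] If $\kappa<\kBP(\rho)$, then $\xi_0$ is not a solution of \eqref{eq:bp}.
\end{enumerate}
\end{theorem}

Recovery of a sign pattern implies recovery of its restrictions. Also, $\kBP$ is concave and hence continuous on $(0,1)$. The same threshold therefore applies to a uniformly chosen support of size $\rho n+o(n)$ with random signs.

\subsection{Aggregate behaviour and large coordinates}

Both theorems follow from the next two results. Let $(V,\nu)$ be either $(L,\kappa)$ or $(L^\perp,1-\kappa)$. Let $z\sim\mathrm N(0,H/\kappa)$ and $U_1,\dots,U_n\sim\mathrm U(0,1)$ be independent.

\begin{theorem}\label{thm:amp}
Assume (i)--(iii), and let $h$ be $\nu$-admissible. There are $C<\infty$ and $\varrho\in(0,1)$ such that, for every integer $t\ge1$, one can construct jointly with $z,U_1,\dots,U_n$ a random vector $v\in V$ with the following properties.
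\begin{enumerate}
\item[(a)] $\E\exp(w^\top v)\le\exp(C^t\|w\|_2^2)$ for all $w\in\R^n$.
\item[(b)] There is a centred normal variable $\Delta$, possibly dependent on $(Z,G,U)$, with $\var\Delta\le C\varrho^t$ and
\[
\frac1n\sum_{i=1}^n\psi(z_i,U_i,v_i)\overset{p}{\longrightarrow}\E\psi(Z,U,h_GG+h_\perp+\Delta).
\]
Here $\psi$ is any measurable function of polynomial growth that is almost surely continuous at the random point on the right.
\end{enumerate}
\end{theorem}

The vector $v$ belongs to $V$ exactly, but resembles $h$ only on average. The next result controls what the average misses.

\begin{theorem}\label{thm:spike}
Assume (i)--(iii). There are constants $C$ and $K_0$, depending only on $\kappa$ and $C_0$, with the following property. Let $a\in\R^n$ be random, with $\E\exp(w^\top a)\le\exp(\|w\|_2^2/2)$ for all $w$. Then, with high probability,
\[
\Big|\sum_{i=1}^na_i(u_i-K)_+\Big|\le CK^{-1/64}\,n
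\]
simultaneously for all $K\ge K_0$ and all $u\in V$ with $\|u\|_1\le n$.
\end{theorem}

Thus $V$ may contain sparse vectors, but too few of them for any to align with a given sub-Gaussian vector.

\section{Illustration: Hadamard designs and Boolean functions}

Let $X^\top=[I_p\;\,O_p]$, where $O_p$ is an orthonormal Hadamard, Hartley or discrete cosine matrix. This is the real spikes-and-sines dictionary, and $\kappa=1/2$. Theorem~\ref{thm:bp} shows that a random signed combination of up to about $0.38p$ of its columns is recovered exactly. Subsampled transforms are also covered.

\begin{proposition}\label{prop:sub}
Take an $n\times n$ orthogonal matrix whose entries are uniformly $O(n^{-1/2})$. Form $X$ by keeping each column independently with probability $\kappa$. Then (i)--(iii) hold with high probability. The same is true if one prescribed column is always kept.
\end{proposition}

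Apply this to the Walsh--Hadamard matrix of order $n=2^d$, keeping the constant column. After rescaling, its columns are the multilinear monomials on $\{-1,1\}^d$. When $\theta_0=\gamma=0$, the responses form a uniformly random Boolean function, and $\kML=\min(1+t_0^2+t_1^2)/2=1/2$. Theorem~\ref{thm:ml}(b) gives the following.

\begin{corollary}
For every $\epsilon>0$ there is a set of at most $(1/2+\epsilon)2^d$ monomials such that, as $d\to\infty$, all but a vanishing fraction of the functions $\{-1,1\}^d\to\{-1,1\}$ are signs of linear combinations of these monomials.
\end{corollary}

The number of monomials required is studied by O'Donnell and Servedio (2008). The best earlier bound that we know for almost all functions is $0.617\cdot2^d$ (Amano, 2010).

\section{Concluding remarks}

For designs with equal leverages and an incoherent hat matrix, randomness in the signal and the responses is enough to produce both Gaussian phase transitions. Shrinking the responses supplies strict inequalities. Smoothing them makes the AMP iterates Lipschitz functions of normal variables, and so gives the sub-Gaussian bound that Theorem~\ref{thm:spike} needs.

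Several cases remain open. Monajemi et al.\ (2013) also consider complex and nonnegative signals, which we do not treat. Theorem~\ref{thm:ml} does not identify the exceptional directions of $\beta_0$. We also do not treat unequal leverages, or values of $\kappa$ on the curves.

\section*{Supplementary Material}
\setcounter{section}{0}
\renewcommand{\thesection}{S\arabic{section}}

Below, $c$ and $C$ are positive constants that do not depend on $n$ and may change from line to line. For scalar random variables, $\|\cdot\|_q$ is the $L^q$ norm. We use Gaussian concentration in the following form: a centred $B$-Lipschitz function $f$ of a standard normal vector satisfies $\E e^{f}\le e^{B^2/2}$.

\section{Proof of Proposition \ref{prop:dy}}

We first record an identity. Suppose that $h^\circ+u^\circ=t_0+t_1Z+G$, where $u^\circ$ is orthogonal to $1$, $Z$ and $h^\circ$. Put $\kappa^\circ=\|u^\circ\|_2^2$. Taking the inner product with $u^\circ$ gives $u^\circ_G=\kappa^\circ$, and so
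\begin{equation}\label{eq:id}
u^\circ_G=\kappa^\circ,\qquad h^\circ_G=1-\kappa^\circ,\qquad
\|h^\circ_\perp\|_2^2=\|u^\circ_\perp\|_2^2=\kappa^\circ(1-\kappa^\circ).
\end{equation}
Constants in this section do not depend on $\alpha$.

\paragraph{Existence.}
On the closed convex cone $\mathcal K$ we have $\|h\|_2\le C(|h_0|+|h_Z|+h_G)$. Split $\E(hZ)$ and $\E(hG)$ according to whether $|Z|$ and $|G|$ exceed a large constant, and apply Cauchy--Schwarz to the tails. This gives
\begin{equation}\label{eq:l1l2}
\|h\|_2\le C\|h\|_1\qquad(h\in\mathcal K).
\end{equation}
Because the responses are shrunk, $\zeta(h)-y^*h\ge\lambda|h|/2$. The objective is thus convex, continuous and coercive on $\mathcal K$, and a minimiser exists.

\paragraph{Part (a).}
Optimality gives $\E(rh)=0$ and $\E(rk)\le0$ for all $k\in\mathcal K$. Hence $r_0=r_Z=0$ and $\kappa^{1/2}\|r_\perp\|_2\le-(1-\kappa)^{1/2}r_G$.

If $h_G=0$, then $h$ is affine in $Z$, so $r$ does not depend on $G$. Then $r_G=0$, which forces $r=0$. This is impossible because $y^*$ depends on $U$. If $r_G=0$, then $r=0$, so $h=\operatorname{logit}y^*$ and $h_G=0$. Therefore $h_G>0>r_G$.

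Now $0=\E(rh)\le r_Gh_G+\|r_\perp\|_2\|h_\perp\|_2\le0$. Both cone inequalities must be equalities, and $h_\perp=br_\perp$ for some $b>0$. With $\sigma=h_G/(1-\kappa)$, we obtain
\[
\|h_\perp\|_2^2=\kappa(1-\kappa)\sigma^2,\qquad br_G=-\kappa\sigma,\qquad h-br=W:=h_0+h_ZZ+\sigma G .
\]
Thus $h+b\zeta'(h)=W+by^*$, so $h$ and $r$ are Lipschitz. The derivative $\partial_Gh=\sigma/\{1+b\zeta''(h)\}$ lies strictly between $0$ and $\sigma$. By Gaussian integration by parts, its mean is $(1-\kappa)\sigma$. Its variance is therefore less than $\kappa(1-\kappa)\sigma^2$. This verifies \eqref{eq:adm} for $h$ with $\nu=\kappa$, and for $-br=W-h$ with $\nu=1-\kappa$.

\paragraph{Part (b).}
The minimum in \eqref{eq:kml} is attained and lies in $(0,1/2]$, since both labels have positive probability given $Z$. Let $W^\circ=t_0+t_1Z+G$ attain it. Set $h^\circ=Y(YW^\circ)_+$ and $u^\circ=-Y(YW^\circ)_-$. By the first-order conditions, \eqref{eq:id} applies with $\kappa^\circ=\kML$.

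If $\kappa>\kML$, then $h^\circ$ is interior to $\mathcal K$. For a small $\epsilon>0$, the function $k=Y+h^\circ/\epsilon$ then belongs to $\mathcal K$ and has $Yk\ge1$. Note that
\begin{equation}\label{eq:loss}
\zeta(h)-y^*h=\zeta(-Yh)+(y-y^*)h .
\end{equation}
Put $\Lambda=\log(1/\lambda)$. Evaluating the objective at $\Lambda k$ shows that its minimum is at most $C\lambda\Lambda$. The bound $\zeta(h)-y^*h\ge\lambda|h|/2$ and \eqref{eq:l1l2} give $\|h\|_2\le C\Lambda$. Then \eqref{eq:loss} gives
\[
\E(1-Yh)_+\le C\E\zeta(-Yh)\le C\lambda\Lambda .
\]
The variable $h$ lies between $W$ and $\operatorname{logit}y^*$, and $W$ is normal with $\|W\|_2\le C\Lambda$. So $\|h\|_{2q-1}\le C\Lambda$, and Cauchy--Schwarz yields $\E(1-Yh)_+^q\le C\lambda^{1/2}\Lambda^q\to0$.

\paragraph{Part (c).}
Let $\kappa<\kML$. We claim that $\E(Yk)_-\ge c\|k\|_2$ for all $k\in\mathcal K$. Otherwise, take unit vectors in $\mathcal K$ along which the left side tends to zero, and let $k\in\mathcal K$ be a weak subsequential limit. Then $Yk\ge0$. Also $k\neq0$, because $|k_0|+|k_Z|+k_G$ is bounded below along the sequence. By \eqref{eq:id},
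\[
0\ge\E(u^\circ k)\ge k_G\left[\kML-\{\kML(1-\kML)\kappa/(1-\kappa)\}^{1/2}\right].
\]
The bracket is positive, so $k_G=0$ and $k$ is affine in $Z$. Then $Yk\ge0$ forces $k=0$, a contradiction.

Comparison with the zero function and \eqref{eq:loss} now give $\log2\ge(c-2\lambda)\|h\|_2$. So $\|h\|_2$ stays bounded as $\alpha\to1$. We have $Yr=\zeta'(-Yh)+Y(y^*-y)$. For $B=1/\zeta'(-K)$, this gives
\[
(1-BYr)_+\le\ind\{Yh>K\}+B|y^*-y| .
\]
Choose $K$ large and then $\alpha$ close to one. \qed

\section{Proof of Theorem \ref{thm:amp}}

Let $Q$ be the orthogonal projection onto $V$, and put $M=(Q-\nu I)/\{\nu(1-\nu)\}^{1/2}$. Then
\begin{equation}\label{eq:M}
\|M\|_{\rm op}\le C,\qquad\max_{i,j}|M_{ij}|\to0,\qquad M^2=I+\frac{1-2\nu}{\{\nu(1-\nu)\}^{1/2}}M .
\end{equation}
Take a standard normal $\omega=(\omega^1,\omega^2,\omega^3)\in\R^{3n}$. Set $z=\kappa^{-1/2}H\omega^1$, $z'=\nu^{-1/2}Q\omega^2$, $\varepsilon=\omega^3$ and $U_i=2\Phi(|\varepsilon_i|)-1$, where $\Phi$ is the standard normal distribution function.

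\subsection{Polynomial recursions}

We use a tree expansion, as in Bayati et al.\ (2015) and Jones and Pesenti (2025). Normality comes from small contractions, as in Nualart and Peccati (2005). The norm bounds are of the type in Mingo and Speicher (2012).

For a tensor $k\in(\R^{3n})^{\otimes d}$, let $\mathcal I(k)=\sum k_{a_1\dots a_d}\wick{\omega_{a_1}\cdots\omega_{a_d}}$, where colons denote the Wick product. We call the $d$ indices \emph{legs}. Three standard facts are used (Janson, 1997).
\begin{itemize}
\item $\E\{\mathcal I(k)\mathcal I(k')\}$ is the sum, over bijections between the legs of $k$ and of $k'$, of the corresponding inner products.
\item $\mathcal I(k)\mathcal I(k')$ is the sum, over partial matchings between those legs, of $\mathcal I$ applied to the contracted tensor.
\item On Gaussian polynomials of bounded degree, all finite $L^q$ norms are equivalent, uniformly in the dimension.
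\end{itemize}

A \emph{tree} is either one of three leaves $\mathsf z,\mathsf z',\mathsf e$, or a symbol $[F]$, where $F$ is a finite multiset of at least two trees. Any finite multiset of trees is a \emph{forest}. For the leaves, choose vectors $k_{\tau,i}$ so that $\mathcal I(k_{\tau,i})$ equals $z_i$, $z_i'$ and $\varepsilon_i$, respectively. Fix an order within each forest, and define
\[
k_{F,i}=\bigotimes_{\tau\in F}k_{\tau,i},\qquad k_{[F],i}=\sum_jM_{ij}k_{F,j},\qquad g_{F,i}=\mathcal I(k_{F,i}).
\]
We identify a tree with the forest containing it once, and set $g_{\emptyset,i}=1$. Then $g_{[F]}=Mg_F$.

For the limit, take independent centred normal variables $G_\tau$. Write $G_F$ for the Wick product of $(G_\tau)_{\tau\in F}$. Leaves have variance one and, recursively, $\var G_{[F]}=\E G_F^2$. The $G_F$ form an orthogonal basis of $L^2$. Hence $G_F\mapsto G_{[F]}$ extends to a linear isometry $\mathcal W$ on the orthogonal complement of the affine functions. Its values are normal and independent of the leaves. For a polynomial $R$ in the $G_\tau$, let $R[g]\in\R^n$ have $i$th entry obtained by substituting $g_{\tau,i}$ for $G_\tau$.

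\begin{lemma}\label{lem:tree}
If $R=\sum_Fc_FG_F$ is a finite sum, then $\E\|R[g]-\sum_Fc_Fg_F\|_2^2=o(n)$. For finitely many trees and any continuous $\psi$ of polynomial growth, $n^{-1}\sum_i\psi\{(g_{\tau,i})_\tau\}\to\E\psi\{(G_\tau)_\tau\}$ in $L^1$.
\end{lemma}

\begin{proof}
\emph{Step 1: norms.} Split the legs of a forest $F$ into sets $A$ and $B$, and view $k_{F,j}$ as a matrix $T_j$ from the $B$ legs to the $A$ legs. We claim that
\begin{equation}\label{eq:frame}
\Big\|\sum_jT_j^\top T_j\Big\|_{\rm op}\le C\quad\text{if }B\ne\emptyset,\qquad
\Big\|\sum_jT_jT_j^\top\Big\|_{\rm op}\le C\quad\text{if }A\ne\emptyset .
\end{equation}
In particular, all $\|T_j\|_{\rm op}$ and all Euclidean norms $\|k_{F,j}\|_2$ are bounded.

For leaves, \eqref{eq:frame} holds because their covariance matrices have bounded norm. For a forest, apply the inductive bound to one tree with a leg in the required set, and bound the other tensor factors by their operator norms. Passing from $F$ to $[F]$ multiplies the bounds by at most $\|M\|_{\rm op}^2$. This proves \eqref{eq:frame}.

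Now let $|F|\ge2$, and let $A$ and $B$ both be nonempty. We can choose a member of $F$ with a leg in $A$ such that the remaining members have a leg in $B$. Accordingly, write $T_j=T_j'\otimes T_j''=(T_j'\otimes I)(I\otimes T_j'')$. Cauchy--Schwarz and \eqref{eq:frame} give
\begin{equation}\label{eq:sup}
\Big\|\sum_jw_jT_j\Big\|_{\rm op}\le C\|w\|_\infty\qquad(w\in\R^n).
\end{equation}
Taking $w$ to be a row of $M$ gives the following fact.
\begin{itemize}
\item[($*$)] For every split of the legs of a tree $\tau$ into two nonempty sets, $k_{\tau,i}$ has operator norm $o(1)$, uniformly in $i$.
\end{itemize}

\emph{Step 2: covariances.} Let $\Gamma^{FF'}_{jl}=\E(g_{F,j}g_{F',l})$. These entries are uniformly bounded. Write $\Gamma\sim c$ if $n^{-1}\sum_j\max_l|\Gamma_{jl}-c\ind\{j=l\}|\to0$. We show by induction that $\Gamma^{\tau\tau'}\sim\E(G_\tau G_{\tau'})$. For two leaves this follows from (ii) and (iii). For a leaf and a non-leaf the covariance is zero, because the numbers of legs differ.

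Let $|F|,|F'|\ge2$, and consider a bijection between their legs. If it does not match whole trees to whole trees, then a tree of one forest is split properly by the set of legs of a tree of the other. Across that split, the tensor of the first forest has operator norm $o(1)$ by ($*$), and that of the second has rank one. The inner product is thus $o(1)$ uniformly. The other bijections contribute the sum, over matchings of trees, of $\prod\Gamma^{\tau\tau'}_{jl}$. By induction and Wick's formula, $\Gamma^{FF'}\sim c$, where $c=\E(G_FG_{F'})$.

The tensor $k_{F,j}$ has rank one across the split between its first tree and the rest. Applying \eqref{eq:sup} to $F'$ with a vector of signs therefore gives $\sum_l|\Gamma^{FF'}_{jl}|\le C$. Together with $\Gamma^{FF'}\sim c$, this shows that $\Gamma^{FF'}-cI$ has squared Frobenius norm $o(n)$. By \eqref{eq:M}, $\Gamma^{[F][F']}=M\Gamma^{FF'}M\sim c$, which completes the induction.

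\emph{Step 3: products.} The product formula gives
\begin{equation}\label{eq:wick}
g_{F,i}\,g_{\tau,i}=g_{F+\tau,i}+\sum_{\tau'\in F}\Gamma^{\tau\tau'}_{ii}g_{F-\tau',i}+o(1)
\end{equation}
in $L^2$, uniformly in $i$. To see this, consider any partial matching not displayed. It either uses a proper nonempty subset of the legs of some tree, or matches $\tau$ with two or more whole trees. In both cases ($*$) shows that the contracted tensor has norm $o(1)$.

By Step 2, \eqref{eq:wick} is the recursion for Wick products, up to an error whose mean square, averaged over $i$, tends to zero. Equivalence of moments shows that multiplication by $g_{\tau,i}$ preserves such errors. Induction on the degree proves the first assertion.

Finally, \eqref{eq:frame} gives $\E(\sum_ig_{F,i})^2\le Cn$ for $F\ne\emptyset$. All empirical moments therefore converge in probability to the normal moments. The method of moments and uniform integrability give the second assertion.
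\end{proof}

\subsection{Lipschitz recursions}

Put $a_1=\{(1-\nu)/\nu\}^{1/2}/h_G$ and $a_0=(1-a_1^2\E h_\perp^2)^{1/2}$. By \eqref{eq:adm}, $a_0$ is real. Starting from $g^0=z'$, define
\[
e_i^t=h_\perp(z_i,g_i^t,U_i)-\E h_\perp(z_i,g_i^t,U_i),\qquad g^{t+1}=a_0z'+a_1Me^t .
\]
This is a divergence-free recursion in the sense of Ma and Ping (2017). We take
\[
v=e^t+h_Gg^{t+1}=h_Ga_0z'+Qe^t/\nu\in V .
\]
The vector $v$ is centred and is a $C^t$-Lipschitz function of $\omega$. Gaussian concentration proves (a).

For (b), set $Z=G_{\mathsf z}$, $U=2\Phi(|G_{\mathsf e}|)-1$, $G^0=G_{\mathsf z'}$, and
\[
G^{t+1}=a_0G_{\mathsf z'}+a_1\mathcal W\,h_\perp(Z,G^t,U).
\]
Inductively, $G^t$ is standard normal and independent of $(Z,G_{\mathsf e})$. The argument of $\mathcal W$ is orthogonal to $1$, $Z$ and $G^t$, and is even in $G_{\mathsf e}$. It is therefore orthogonal to all affine functions, as required.

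Write $|\!|\!|w|\!|\!|=\limsup_n(\E\|w\|_2^2/n)^{1/2}$. We claim that, for every $\delta>0$, there is a finite linear combination $\tilde G$ of the $G_\tau$, $\tau\notin\{\mathsf z,\mathsf e\}$, such that
\begin{equation}\label{eq:approx}
\var\tilde G=1,\qquad\|G^t-\tilde G\|_2\le\delta,\qquad|\!|\!|g^t-\tilde G[g]|\!|\!|\le\delta .
\end{equation}
This is clear for $t=0$. Given \eqref{eq:approx}, truncate the Hermite expansion of $h_\perp(Z,\tilde G,U)$ to a polynomial $R=\sum_{|F|\ge2}c_FG_F$ with $L^2$ error at most $\delta$. Since $h_\perp$ is Lipschitz and centring contracts $L^2$ norms, Lemma~\ref{lem:tree} gives
\begin{equation}\label{eq:approx2}
\|h_\perp(Z,G^t,U)-R\|_2\le C\delta,\qquad \Big|\!\Big|\!\Big|e^t-\sum_Fc_Fg_F\Big|\!\Big|\!\Big|\le C\delta .
\end{equation}
Now $M\sum_Fc_Fg_F=(\mathcal WR)[g]$. So $a_0G_{\mathsf z'}+a_1\mathcal WR$, rescaled to unit variance, satisfies \eqref{eq:approx} at time $t+1$ with $C\delta$ in place of $\delta$. This proves the claim.

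By \eqref{eq:approx}, \eqref{eq:approx2} and Lemma~\ref{lem:tree}, the empirical law of $(z_i,U_i,v_i)$ converges weakly in probability. The limit is the law in (b), with $G=G^t$ and $\Delta=h_G(G^{t+1}-G^t)$. Part (a) bounds all moments, so the stated test functions are allowed.

It remains to bound $\var\Delta$, which we do as in Bolthausen (2014). Let $G',G''$ be jointly normal, each standard, with correlation $x$, and independent of $(Z,U)$. Expand $h_\perp$ in Hermite polynomials of its second argument, and use $1-x^k\le k(1-x)$ on $[-1,1]$. This gives
\[
\|h_\perp(Z,G',U)-h_\perp(Z,G'',U)\|_2^2\le\var(\partial_Gh)\,\|G'-G''\|_2^2 .
\]
By \eqref{eq:adm}, there is $\varrho\in(0,1)$ with $a_1^2\var(\partial_Gh)\le\varrho$. Hence $\|G^{t+1}-G^t\|_2^2\le4\varrho^t$. \qed

\section{Proof of Theorem \ref{thm:spike}}

We apply Maurey's empirical method on each dyadic scale. Related coverings are used for restricted isometries by Rudelson and Vershynin (2008) and Haviv and Regev (2017).

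Let $A_{ij}=Q_{ij}/(1-Q_{ii})$ for $i\ne j$, and $A_{ii}=0$. Every $w\in V$ satisfies $w=Aw$. By (ii), (iii) and Cauchy--Schwarz, for every $i$ and every index set $J$,
\begin{equation}\label{eq:A}
\|A\|_{\rm op}\le C,\qquad\max_j|A_{ij}|\le Cn^{-1/4},\qquad\sum_{j\in J}A_{ij}^2\le C(|J|/n)^{1/2}.
\end{equation}
Let $\phi(x)=\min\{(x-1)_+,1\}$ act coordinatewise, and let $N(w)=\sum_i\min(|w_i|^{3/2},|w_i|^{1/2})$. For a small constant $c_1$, we show that with high probability
\begin{equation}\label{eq:scale}
|a^\top\phi(w)|\le Cm(m/n)^{1/64}
\end{equation}
for all integers $m\in[n^{1/5},c_1n]$ and all $w\in V$ with $N(w)\le m$.

\paragraph{A short description of $\phi(w)$.}
Fix such $m$ and $w$, and put $\delta=(m/n)^{1/8}$. Let $J=\{j:|w_j|>\delta\}$. Write $w=w'+w''$, where $w'$ is the restriction of $w$ to $J$. Then
\[
|J|\le\delta^{-3/2}m,\qquad\|w''\|_2^2\le\delta^{1/2}m .
\]
Round each $\delta w_j'$ independently to one of the two nearest integers, without bias, to obtain $k\in\mathbb Z^n$. Since $k_j$ is an integer and $\E|k_j|=\delta|w_j'|$,
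\[
\E\sum_j|k_j|^{1/2}\le\sum_{j\in J}\min\{\delta|w_j|,(\delta|w_j|)^{1/2}\}\le\delta^{1/2}m .
\]
Set $\hat w=Ak/\delta$ and $\bar w=Aw'=w-Aw''$. Then $\|\bar w-w\|_2^2\le C\delta^{1/2}m$. At most $8m$ entries of $w$ exceed $1/4$, so at most $Cm$ entries of $\bar w$ exceed $1/2$.

By Hoeffding's lemma and \eqref{eq:A}, each $\hat w_i-\bar w_i$ is centred and sub-Gaussian, with variance proxy at most
\[
C\delta^{-2}(|J|/n)^{1/2}\le C\delta^{5/4}\le C\delta .
\]
The entries with $\bar w_i>1/2$ thus contribute at most $C\delta m$ to $\E\|\phi(\hat w)-\phi(\bar w)\|_2^2$. For the other entries, $\phi(\bar w_i)=0$ and $\Pr\{\phi(\hat w_i)\ne0\}\le e^{-c/\delta}$. Since $m=\delta^8n$, we have $ne^{-c/\delta}\le C\delta m$. By Markov's inequality, some realisation of $k$ satisfies
\begin{equation}\label{eq:cover}
\sum_j|k_j|^{1/2}\le C\delta^{1/2}m,\qquad|\operatorname{supp}\phi(\hat w)|\le Cm,\qquad\|\phi(\hat w)-\phi(w)\|_2^2\le C\delta^{1/2}m .
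\end{equation}

\paragraph{A union bound.}
For $b\ge1$, the number of $k\in\mathbb Z^n$ with $\sum_j|k_j|^{1/2}\le m'$ is at most
\[
e^{bm'}\Big(\sum_{l\in\mathbb Z}e^{-b|l|^{1/2}}\Big)^n\le\exp(bm'+Cne^{-b}).
\]
Take $m'=C\delta^{1/2}m$ and $b=\log(n/m')$. The first two conditions in \eqref{eq:cover} then define a deterministic family of at most $\exp(C\delta^{1/4}m)$ vectors $\phi(\hat w)$. Each has squared norm at most $Cm$. With probability at least $1-2\exp(-\delta^{1/4}m)$, all of them satisfy
\[
|a^\top\phi(\hat w)|\le C\delta^{1/8}m .
\]
Next, take a union bound over index sets of size $Cm$ and over $1/2$-nets of their unit spheres. With probability at least $1-e^{-m}$, every restriction of $a$ to such a set has norm at most $C\{m\log(n/m)\}^{1/2}$. The vector $\phi(w)-\phi(\hat w)$ has at most $Cm$ nonzero entries, so
\[
|a^\top\{\phi(w)-\phi(\hat w)\}|\le C\delta^{1/4}m\{\log(1/\delta)\}^{1/2}\le C\delta^{1/8}m .
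\]
Since $\delta^{1/4}m\ge n^{1/5-1/32}$, the failure probabilities sum over $m$ to $o(1)$. This proves \eqref{eq:scale}.

\paragraph{Summing the scales.}
Let $u\in V$ with $\|u\|_1\le n$. By \eqref{eq:A}, $\|u\|_\infty\le Cn^{3/4}$. Hence
\[
(u_i-K)_+=\sum_\ell\ell\,\phi(u_i/\ell),
\]
where $\ell$ runs over those of $K,2K,4K,\dots$ that are at most $Cn^{3/4}$. Let $m_\ell=\lceil\max\{N(u/\ell),n^{1/5}\}\rceil$. Since $N(u/\ell)\le n/\ell$, for large $n$ we have $m_\ell\le2n/\ell\le2n/K$. This is at most $c_1n$ when $K\ge K_0=2/c_1$.

Summing geometric series in each coordinate gives $\sum_\ell\ell N(u/\ell)\le C\|u\|_1$. Therefore $\sum_\ell\ell m_\ell\le Cn+Cn^{3/4+1/5}\le Cn$. Apply \eqref{eq:scale} to each $u/\ell$, multiply by $\ell$, and sum. \qed

\section{Proof of Theorem \ref{thm:ml}}

Generate the responses as $y_i=\ind\{U_i<\pi_i\}$, where $\pi_i=\zeta'(\theta_0+\gamma z_i)$. Let $\chi_i=(U_i-\pi_i)_+$. The vector $\chi$ is a Lipschitz function of $\omega$, and $\min_i\E\chi_i\ge c$. Theorem~\ref{thm:spike} applies to a constant multiple of $\chi-\E\chi$.

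Let $V$ be $L$ or $L^\perp$, and let $u\in V$ be concordant with $\|u\|_1=n$. Then $\chi_i=0$ whenever $u_i>0$. So, with high probability, for all such $u$ and all $K\ge K_0$,
\[
c\sum_i(u_i-K)_+\le\sum_i(\E\chi_i-\chi_i)(u_i-K)_+\le CK^{-1/64}n .
\]
Using $(\pi_i-U_i)_+$ gives the same bound for $-u$. For $b>1$ we have $|x|^b=b(b-1)\int_0^\infty K^{b-2}(|x|-K)_+\,dK$. Taking $b=129/128$ yields
\[
\frac1n\sum_i|u_i|^{129/128}\le C .
\]
For any $v\in V^\perp$, we have $\sum_i|u_i|Y_iv_i=u^\top v=0$. By H\"older's inequality,
\[
1=\frac1n\sum_i|u_i|(1-Y_iv_i)\le C\Big\{\frac1n\sum_i(1-Y_iv_i)_+^{129}\Big\}^{1/129}.
\]
There is therefore a constant $c_2>0$, not depending on $\alpha$ or $t$, with the following property. With high probability, $V$ contains no concordant vector if some $v\in V^\perp$ satisfies
\begin{equation}\label{eq:crit}
\frac1n\sum_i(1-Y_iv_i)_+^{129}<c_2 .
\end{equation}

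Let $\kappa>\kML$. By Proposition~\ref{prop:dy}(b), fix $\alpha$ with $\E(1-Yh)_+^{129}<c_2/2$. Apply Theorem~\ref{thm:amp} to $h$ and $L$ with $t$ large. Add $h_0+h_Zz_i$ to the $i$th entry of the resulting vector. It stays in $L$, because $L$ contains $z$ and the constants. It satisfies \eqref{eq:crit} with high probability. So $L^\perp$ contains no concordant vector, and the data are completely separated.

Let $\kappa<\kML$. By Proposition~\ref{prop:dy}(c), fix $\alpha$ and $B$ with $\E(1-BYr)_+^{129}<c_2/2$. Apply Theorem~\ref{thm:amp} to $-r$ and $L^\perp$ with $t$ large, and multiply the resulting vector by $-B$. Since $r_0=r_Z=0$, it satisfies \eqref{eq:crit} with high probability. So $L$ contains no concordant vector, and the ML estimate exists. \qed

\section{Proof of Theorem \ref{thm:bp}}

Let $S$ be the support of $s$. The directional derivative of $\|\cdot\|_1$ at $\xi_0$ in direction $u$ is $s^\top u+\|u_{S^c}\|_1$. If it is positive for every nonzero $u\in L^\perp$, then $\xi_0$ is the unique solution. If it is negative for some $u\in L^\perp$, then $\xi_0$ is not a solution.

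\paragraph{Shrinking and smoothing.}
Generate $s_i=s(U_i)$, where $s(U)=\ind\{U<\rho/2\}-\ind\{U>1-\rho/2\}$. The minimiser $\vartheta$ in \eqref{eq:kbp} is positive and satisfies
\begin{equation}\label{eq:foc}
\rho\vartheta=(1-\rho)\E(|G|-\vartheta)_+ .
\end{equation}
Let $[x]_\vartheta$ be the projection of $x$ onto $[-\vartheta,\vartheta]$. Define
\[
h^\circ=\vartheta s(U)+\{1-|s(U)|\}[G]_\vartheta,\qquad u^\circ=G-h^\circ .
\]
Both are centred and free of $Z$, and \eqref{eq:foc} says that they are orthogonal. So \eqref{eq:id} holds with $\kappa^\circ=\kBP(\rho)\in(0,1)$. Their derivatives in $G$ take values in $\{0,1\}$, and so have variance $\kappa^\circ(1-\kappa^\circ)$. Both inequalities in \eqref{eq:adm} are therefore strict for $(h^\circ,\nu=\kappa)$ if $\kappa>\kappa^\circ$, and for $(u^\circ,\nu=1-\kappa)$ if $\kappa<\kappa^\circ$.

For small $\lambda>0$, let $\tilde s(U)$ equal $s(U)$ where $s(U)\ne0$, vanish on $[\rho/2+\lambda,1-\rho/2-\lambda]$, and be linear in between. Put
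\[
h^\lambda=\vartheta\tilde s(U)+(1-\lambda)\{1-|\tilde s(U)|\}[G]_\vartheta .
\]
This function is Lipschitz and centred. As $\lambda\to0$, it and its derivative in $G$ converge in $L^2$ to those of $h^\circ$.

\paragraph{Part (b).}
Let $\kappa<\kappa^\circ$ and $f=G-h^\lambda-\epsilon\tilde s(U)$. By \eqref{eq:foc},
\[
\E\left[s(U)f+\ind\{s(U)=0\}|f|\right]\to-\epsilon\rho\qquad(\lambda\to0).
\]
Choose $\epsilon>0$ and then $\lambda$ small, so that $f$ is $(1-\kappa)$-admissible and this expectation is negative. Apply Theorem~\ref{thm:amp} to $f$ and $L^\perp$ with $t$ large. With high probability, the resulting vector has negative directional derivative.

\paragraph{Part (a): an approximate inequality.}
Let $\kappa>\kappa^\circ$. By continuity, fix $\rho'\in(\rho,1)$ with $\kappa>\kBP(\rho')$. Fix $\lambda$ so that $h^\lambda$ is $\kappa$-admissible and $\rho+2\lambda<\rho'$. Let $D=\{i:\tilde s(U_i)=0\}$. We first show that
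\begin{equation}\label{eq:nsp}
\sup_{u\in L^\perp,\ \|u\|_1\le1}\left(s^\top u-\|u_{S^c}\|_1+\lambda\|u_D\|_1\right)\overset{p}{\longrightarrow}0 .
\end{equation}

Let $v\in L$ come from Theorem~\ref{thm:amp} applied to $h^\lambda/\vartheta$. Put
\[
w_i=\ind\{i\notin S\}-\lambda\ind\{i\in D\}\ge0,\qquad d_i=(|s_i-v_i|-w_i)_+ .
\]
By the construction of $h^\lambda$, the limiting counterpart of $d_i$ is at most $|\Delta|$. For $\eta>0$, it follows that $n^{-1}\sum_i(d_i-\eta)_+$ converges in probability to a number that is at most $C\exp(-c\eta^2\varrho^{-t})$.

Let $u\in L^\perp$ with $\|u\|_1\le n$, and write $u_i=[u_i]_K+(u_i-K)_+-(-u_i-K)_+$. Apply Theorem~\ref{thm:spike} to $\pm u$, once with $a=s$ and once with a rescaled $v$. Since $v^\top u=0$, with high probability and uniformly in $u$,
\begin{align*}
s^\top u=(s-v)^\top u&\le\sum_i|s_i-v_i|\,|[u_i]_K|+C^{t}K^{-1/64}n\\
&\le\sum_iw_i|u_i|+\eta n+K\sum_i(d_i-\eta)_++C^{t}K^{-1/64}n .
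\end{align*}
Take $K=\exp(t^2)$, with $t$ large and fixed. Each of the last two terms is then at most $\eta n$ with high probability. As $\eta$ is arbitrary, \eqref{eq:nsp} follows.

\paragraph{Part (a): exact recovery.}
It remains to exclude vectors of $L^\perp$ with little mass on $D$. Define $s'$ and $S'$ from the same $U_i$, with $\rho'$ in place of $\rho$. The signs $s_i'$, $i\in S'$, are independent and uniform given $(S',D)$. For small $\epsilon>0$, let
\[
\mathcal U=\{u\in L^\perp:\|u\|_1\le1,\ \|u_{(S')^c}\|_1\le\epsilon\}.
\]
This set depends only on $S'$. The supremum in \eqref{eq:nsp} lies in $[0,1]$, so it also tends to zero in mean. Applying this at density $\rho'$ gives
\[
\E\sup_{u\in\mathcal U}s'^\top u\le\epsilon+o(1).
\]
Given $S'$, the indicators $b_i=\ind\{i\in D\}$, $i\in S'$, are independent with mean $\mu=1-(\rho+2\lambda)/\rho'>0$. We use symmetrisation and the contraction inequality, by which applying $1$-Lipschitz maps to the coordinates does not increase the expected supremum of a Rademacher sum (Ledoux and Talagrand, 1991, Section 4.2). They give
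\[
\E\sup_{u\in\mathcal U}\sum_{i\in S'}(\mu-b_i)|u_i|\le2\E\sup_{u\in\mathcal U}\sum_{i\in S'}s_i'b_i|u_i|\le2\E\sup_{u\in\mathcal U}s'^\top u\le2\epsilon+o(1).
\]
The suprema are nonnegative, because $0\in\mathcal U$.

Suppose that some nonzero vector in $L^\perp$ has nonpositive directional derivative. After a change of sign and scale, we have $u\in L^\perp$ with $\|u\|_1=1$ and $s^\top u\ge\|u_{S^c}\|_1$. By \eqref{eq:nsp}, $\|u_D\|_1\le\epsilon$, outside an event of probability $o(1)$. Since $(S')^c\subset D$, we then have $u\in\mathcal U$ and
\[
\sum_{i\in S'}(\mu-b_i)|u_i|\ge\mu(1-\epsilon)-\epsilon .
\]
By Markov's inequality, this has probability at most $2\epsilon/\{\mu(1-\epsilon)-\epsilon\}+o(1)$. Let $\epsilon\to0$. \qed

\section{Proof of Proposition \ref{prop:sub}}

Let $f_1,\dots,f_n$ be the orthonormal columns and $b_1,\dots,b_n$ the selection indicators. Then $H-\kappa I=\sum_k(b_k-\kappa)f_kf_k^\top$. Each entry is sub-Gaussian with variance proxy $C/n$. A union bound gives (ii), and taking the trace gives (i).

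The $\ell_4$ norm of the $i$th row of $H-\kappa I$ has mean at most $Cn^{-1/4}$. As a function of $b$, it is convex, and it is $Cn^{-1/2}$-Lipschitz because the $f_k$ are orthonormal. Talagrand's (1995) inequality states that a convex $B$-Lipschitz function of independent variables in $[0,1]$ exceeds its median by $x$ with probability at most $C\exp(-cx^2/B^2)$. So this norm is $O(n^{-1/4})$ except with probability $C\exp(-cn^{1/2})$. A union bound over $i$ gives (iii). Keeping one more column changes each entry of $H$ by $O(1/n)$, which affects none of the conditions. \qed

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt\parsep=1pt}
\item Abbasi, E., Salehi, F. and Hassibi, B. (2019). Universality in learning from linear measurements. \emph{NeurIPS} 32.
\item Albert, A. and Anderson, J. A. (1984). On the existence of maximum likelihood estimates in logistic regression models. \emph{Biometrika} 71.
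\item Amano, K. (2010). New upper bounds on the average PTF density of Boolean functions. \emph{ISAAC}.
\item Amelunxen, D., Lotz, M., McCoy, M. B. and Tropp, J. A. (2014). Living on the edge: phase transitions in convex programs with random data. \emph{Inf. Inference} 3.
\item Bayati, M., Lelarge, M. and Montanari, A. (2015). Universality in polytope phase transitions and message passing algorithms. \emph{Ann. Appl. Probab.} 25.
\item Bayati, M. and Montanari, A. (2011). The dynamics of message passing on dense graphs, with applications to compressed sensing. \emph{IEEE Trans. Inf. Theory} 57.
\item Bellec, P. C. and Koriyama, T. (2025). Phase transitions for the existence of unregularized M-estimators in single index models. \emph{ICML}.
\item Bolthausen, E. (2014). An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.} 325.
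\item Cand\`es, E. J. and Plan, Y. (2009). Near-ideal model selection by $\ell_1$ minimization. \emph{Ann. Statist.} 37.
\item Cand\`es, E. J. and Sur, P. (2020). The phase transition for the existence of the maximum likelihood estimate in high-dimensional logistic regression. \emph{Ann. Statist.} 48.
\item Cover, T. M. (1965). Geometrical and statistical properties of systems of linear inequalities with applications in pattern recognition. \emph{IEEE Trans. Electron. Comput.} 14.
\item Diaconis, P. and Ylvisaker, D. (1979). Conjugate priors for exponential families. \emph{Ann. Statist.} 7.
\item Donoho, D. L. (2006). High-dimensional centrally symmetric polytopes with neighborliness proportional to dimension. \emph{Discrete Comput. Geom.} 35.
\item Donoho, D. L. and Tanner, J. (2009). Observed universality of phase transitions in high-dimensional geometry, with implications for modern data analysis and signal processing. \emph{Phil. Trans. R. Soc. A} 367.
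\item Dudeja, R., Lu, Y. M. and Sen, S. (2023). Universality of approximate message passing with semirandom matrices. \emph{Ann. Probab.} 51.
\item Dudeja, R., Sen, S. and Lu, Y. M. (2024). Spectral universality in regularized linear regression with nearly deterministic sensing matrices. \emph{IEEE Trans. Inf. Theory} 70.
\item Haviv, I. and Regev, O. (2017). The restricted isometry property of subsampled Fourier matrices. In \emph{Geometric Aspects of Functional Analysis}. Springer.
\item Janson, S. (1997). \emph{Gaussian Hilbert Spaces}. Cambridge University Press.
\item Jones, C. and Pesenti, L. (2025). Fourier analysis of iterative algorithms. \emph{ICALP}.
\item Ledoux, M. and Talagrand, M. (1991). \emph{Probability in Banach Spaces}. Springer.
\item Ma, J. and Ping, L. (2017). Orthogonal AMP. \emph{IEEE Access} 5.
\item Mingo, J. A. and Speicher, R. (2012). Sharp bounds for sums associated to graphs of matrices. \emph{J. Funct. Anal.} 262.
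\item Monajemi, H., Jafarpour, S., Gavish, M., Stat 330/CME 362 Collaboration and Donoho, D. L. (2013). Deterministic matrices matching the compressed sensing phase transitions of Gaussian random matrices. \emph{Proc. Natl. Acad. Sci.} 110.
\item Montanari, A., Ruan, F., Saeed, B. and Sohn, Y. (2023). Universality of max-margin classifiers. Preprint.
\item Nualart, D. and Peccati, G. (2005). Central limit theorems for sequences of multiple stochastic integrals. \emph{Ann. Probab.} 33.
\item O'Donnell, R. and Servedio, R. A. (2008). Extremal properties of polynomial threshold functions. \emph{J. Comput. Syst. Sci.} 74.
\item Oymak, S. and Tropp, J. A. (2018). Universality laws for randomized dimension reduction, with applications. \emph{Inf. Inference} 7.
\item Rudelson, M. and Vershynin, R. (2008). On sparse reconstruction from Fourier and Gaussian measurements. \emph{Comm. Pure Appl. Math.} 61.
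\item Sterzinger, P. (2026). Proportional-limit asymptotics for Diaconis--Ylvisaker-penalised logistic regression with fitted intercept. arXiv:2609.09831.
\item Sterzinger, P. and Kosmidis, I. (2023). Diaconis--Ylvisaker prior penalized likelihood for $p/n\to\kappa\in(0,1)$ logistic regression. arXiv:2311.07419.
\item Sur, P. and Cand\`es, E. J. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. \emph{Proc. Natl. Acad. Sci.} 116.
\item Talagrand, M. (1995). Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES} 81.
\item Tang, W. and Ye, Y. (2020). The existence of maximum likelihood estimate in high-dimensional binary response generalized linear models. \emph{Electron. J. Stat.} 14.
\item Tropp, J. A. (2008). On the conditioning of random subdictionaries. \emph{Appl. Comput. Harmon. Anal.} 25.
\item Wang, T., Zhong, X. and Fan, Z. (2024). Universality of approximate message passing algorithms and tensor networks. \emph{Ann. Appl. Probab.} 34.
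\end{list}

\end{document}
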